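\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{cor*}{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}\newcommand{\DD}{\mathbb D}
\newcommand{\sO}{\mathscr O}\newcommand{\sE}{\mathscr E}\newcommand{\sF}{\mathscr F}
\newcommand{\sG}{\mathscr G}\newcommand{\sV}{\mathscr V}\newcommand{\sZ}{\mathscr Z}
\newcommand{\cA}{\mathcal A}\newcommand{\cU}{\mathcal U}
\newcommand{\hX}{\widehat X}\newcommand{\Mov}{\mathrm{Mov}^\circ(X)}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\inc}{inc}

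\begin{document}
\title[Projective Donaldson--Uhlenbeck spaces]{Projective Donaldson--Uhlenbeck spaces\\ for movable curves on Moishezon manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a Moishezon manifold, not necessarily projective, and let $\alpha$ be any class in the interior of its cone of movable curves. We prove that the normalised moduli space of $\alpha$-stable vector bundles with fixed Chern character has a canonical \emph{projective} compactification of Donaldson--Uhlenbeck type, on which the Donaldson class of $\alpha$ is ample. These compactifications are constant on the cells of a locally finite rational linear wall structure, and are linked across walls by birational morphisms. In particular, for every Hermitian metric on $X$ the normalised moduli space of irreducible Hermite--Einstein connections is quasi-projective. The construction uses neither a restriction theorem for $\alpha$ nor an ample divisor on $X$.
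\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Slope-stability requires only a way of measuring the degree of a divisor, that is, a curve class. The known constructions of compact moduli spaces require much more, since they use ample divisors throughout.

On a surface there is no difference between the two requirements. Curves are divisors, and a smooth Moishezon surface is projective by the theorem of Chow and Kodaira. Le Potier \cite{LP} and Li \cite{Li} showed that in this case a determinant line bundle is semiample, and that it makes the Donaldson--Uhlenbeck compactification a projective variety.

In dimension $n\ge3$, Greb and Toma \cite{GT} proposed to take movable curve classes as the polarisations, following \cite{Miy,CP}; see also \cite{GKP}. They constructed a projective moduli space of slope-semistable sheaves for every product $H_1\cdots H_{n-1}$ of ample classes, and a chamber structure on the set of powers $H^{n-1}$. For $H^{n-1}$, this space was compared with Tian's gauge-theoretic compactification \cite{Tian} in \cite{GSTW}. For balanced metrics of Hodge--Riemann type, a topological compactification was obtained in \cite{CW}. Three difficulties appear when one tries to treat all movable classes.

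(i) A general movable class is not a complete intersection class. Boundedness for such classes is raised as a question in \cite[Sect.~2.3]{GRT}.

(ii) In \cite{LP,Li,GT}, sections of the determinant bundle come from curves that avoid the singularities of a given sheaf and on which it stays semistable. The curves that approximate a general movable class have base points, and the sheaf may be singular there.

(iii) Stability makes sense on non-projective manifolds, such as Hironaka's threefolds or non-K\"ahler small resolutions of nodal varieties. There one cannot expect projective moduli spaces of Gieseker type. Already the ideal sheaves of points are stable, and they are parametrised by the manifold itself.

\subsection{Main results}
We show that the Donaldson--Uhlenbeck compactification nevertheless exists, and is projective, in all these cases.

Let $X$ be a Moishezon manifold, i.e., a connected smooth proper algebraic space over $\C$. Let $N^1(X)$ be its real N\'eron--Severi space and $N_1(X)$ the dual space. We write $\Mov\subset N_1(X)$ for the interior of the cone of classes that are non-negative on effective divisors. It is non-empty, and for projective $X$ it is the interior of the cone of movable curves \cite{BDPP}.

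An \emph{ideal bundle} is a pair consisting of a polystable reflexive sheaf and an effective cycle of codimension two. A semistable sheaf $F$ has an associated ideal bundle $(F^\sharp,Z_F)$. Here $F^\sharp=(\gr F)^{\vee\vee}$ for a Jordan--H\"older filtration with torsion-free factors, and $Z_F$ is the cycle of $F^\sharp/\gr F$. For a family $\sE$ over a smooth projective curve $T$ we put
\begin{equation}\label{eq:delta}
\delta(\sE)=\nu(\sE)\,c_1(\sE_t)-\pr_{X*}\ch_2(\sE)\in N^1(X),
\end{equation}
where $\nu(\sE)$ is the slope of $\sE$ on a general curve $\{x\}\times T$. If $\det\sE$ is trivial, this is $\pr_{X*}c_2(\sE)$.

\begin{mainthm}
Let $X$ be a Moishezon manifold of dimension $n\ge2$, let $c\in H^*(X,\Q)$ have positive rank, and let $\alpha\in\Mov$. The moduli space of $\alpha$-stable vector bundles with Chern character $c$ is of finite type. Its normalisation $M_\alpha$ is a dense Zariski-open subset of a normal projective variety $\overline M_\alpha$, possibly disconnected. This variety carries an ample real class $L_\alpha$ and a map $u$ with finite fibres to the set of ideal bundles.

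They have the following properties. Let $\sE$ be a flat family of $\alpha$-semistable sheaves over an irreducible normal variety $B$. Suppose that over a dense open subset $B^\circ$ it consists of stable bundles of class $c$, and choose a lift $B^\circ\to M_\alpha$ of the classifying map.
\begin{enumerate}
\item This map extends to a morphism $\Phi_\sE\colon B\to\overline M_\alpha$. Every point of $\overline M_\alpha$ is attained by such a morphism, with $B$ a curve.
\item For all $b\in B$ we have $u(\Phi_\sE(b))=(\sE_b^\sharp,Z_{\sE_b})$.
\item If $B$ is a projective curve, then $\deg\Phi_\sE^*L_\alpha=\delta(\sE)\cdot\alpha$.
\end{enumerate}
The compactification is uniquely determined by (1) and (2).
\end{mainthm}

As far as we know, no such compactification has been constructed before for a general class $\alpha$, even on a projective threefold. We also describe the dependence on $\alpha$, see Theorem~\ref{thm:walls}. Every rational polytope in $\Mov$ is cut by finitely many rational hyperplanes into cells on which $\overline M_\alpha$ is constant. Passing from a cell to one of its faces induces a birational morphism between corresponding components.

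\begin{cor*}
For every Hermitian metric on a Moishezon manifold, the normalised moduli space of irreducible Hermite--Einstein connections on a given smooth vector bundle is quasi-projective, and it has a compactification as in the Main Theorem.
\end{cor*}

Indeed, let $\omega$ be the Gauduchon metric in the conformal class. By the $\partial\bar\partial$-lemma, integration against $\omega^{n-1}$ defines a class $\alpha\in N_1(X)$. It lies in $\Mov$ because the volume of an effective divisor bounds its cohomology class. Now apply the Kobayashi--Hitchin correspondence \cite{LY,LT}.

Our theorem concerns the normalised closure of the locus of vector bundles, whereas \cite{GT} also treats the other components and needs only weak normalisation. We do not compare the topology of $\overline M_\alpha$ with Uhlenbeck convergence of connections.

\subsection{Methods employed in the proof}
As in \cite{LP,Li,GT}, the central point is that a determinant line bundle $\lambda$ is semiample. We do not construct its sections directly. We first build the contraction as a complex space, and then apply the Nakai--Moishezon criterion.

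The first step uses the fact that the complement of a subset of codimension two is pseudoconcave. This yields a slice, in the manner of Kuranishi and Douady, for the deformations of a reflexive sheaf away from its singularities. With the slice we can cut a curve into pieces, move the pieces off the singular set, and glue the restricted sheaves together again. The curve itself need not move. The resulting theta functions resemble the tau functions of \cite{SW}. They provide local coordinates and local trivialisations of $\lambda$.

The second step is an inequality: for a family over a curve $T$, the number $\delta\cdot\alpha$ bounds the degree of $T$ in any parameter space. Its proof uses the Harder--Narasimhan filtration in the direction of $T$, the optimal extensions of Chen and Sun \cite{CS}, and an argument modelled on Koll\'ar's ampleness lemma \cite{Kol}.

The boundedness that we need is proved by moving the polarisation, as in \cite[Sect.~6.2]{GT} and \cite{MPT}. We combine this with the description of movable classes as positive products due to Lehmann and Xiao \cite{LX}.

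\subsection{Outline of the paper}
Section~\ref{s:prelim} introduces ideal bundles and the line bundle $\lambda$. Section~\ref{s:local} contains the local analytic construction. Semiampleness is proved in Section~\ref{s:semiample}, and the moduli space is constructed for rational $\alpha$ in Section~\ref{s:moduli}. Section~\ref{s:walls} proves the boundedness theorem, independently of the earlier sections, and then treats wall-crossing and irrational classes.

\section{Preliminaries}\label{s:prelim}
We use GAGA for proper algebraic spaces freely. By Moishezon's theorem \cite{Moi}, there is a composition $\pi\colon\hX\to X$ of blow-ups along smooth connected centres with $\hX$ projective. We fix it, together with a very ample divisor $H$ on $\hX$. Let $Z_\pi\subset X$ be the image of the exceptional locus. The letter $\kappa$ denotes positive constants, which may change from line to line.

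\subsection{Semistability with respect to movable classes}
If $D$ is a divisor class on a manifold that maps birationally to $X$, then $D\cdot\alpha$ denotes the degree of its push-forward. This defines $\alpha$-(semi)stability on $\hX$ as well as on $X$. Semistable sheaves are torsion-free by definition. For $G\subset F$ put
\[\xi(G)=\frac{\rk G}{\rk F}\,c_1(F)-c_1(G),\]
so that semistability means $\xi(G)\cdot\alpha\ge0$ for all $G$. For compact $K\subset\Mov$ we have
\begin{equation}\label{eq:norm}
\|D\|\le\kappa\,D\cdot\alpha\qquad(\alpha\in K)
\end{equation}
for all effective divisors $D$ on $X$. The same holds for effective divisors on $\hX$ without exceptional components, since they satisfy $D\le\pi^*\pi_*D$.

\begin{lemma}\label{lem:xi}
Let $F$ range over a bounded set of torsion-free sheaves on $\hX$. Then $\|\xi(G)\|\le\kappa(\kappa+\xi(G)\cdot\alpha)$ for all saturated $G\subset F$ and all $\alpha\in K$.
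\end{lemma}
\begin{proof}
Embed $F$ in $\sO(mH)^{\oplus\rk F}$, with $m$ independent of $F$, and let $\widetilde G$ be the saturation of $G$ there. The class $c_1(\widetilde G/G)$ is effective and dominated by the first Chern class of the cokernel of the embedding, so it is bounded. The Pl\"ucker coordinates of $\widetilde G$ span a linear system without fixed components in the class $D=m(\rk G)H-c_1(\widetilde G)$. Thus $\xi(G)-D$ is bounded, and \eqref{eq:norm} applies to $D$.
\end{proof}

In particular, only finitely many classes $\xi(G)$ have degree at most $1$ for some $\alpha\in K$. By Grothendieck's lemma, stability and semistability are therefore Zariski-open in flat families on $\hX$, exactly as in \cite[Prop.~2.3.1]{HL}. Moreover, on a bounded set of $\alpha$-stable sheaves,
\begin{equation}\label{eq:margin}
1+\|\xi(G)\|\le\kappa\,\xi(G)\cdot\alpha\qquad\text{for saturated }G\text{ with }0<\rk G<\rk F.
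\end{equation}
To apply these facts to a family on $X$, we shrink its base and pull back modulo torsion.

Fix $c$, of rank $r$. A \emph{limit sheaf} is a torsion-free sheaf on $\hX$ that lies in the closure, in the stack of coherent sheaves, of the locus of vector bundles with Chern character $\pi^*c$. Equivalently, it is a torsion-free fibre of a flat family over a smooth curve whose other fibres are such bundles. The following is proved in Section~\ref{ss:bounded}.

\begin{thm}[Boundedness of limit sheaves]\label{thm:bounded}
Let $K\subset\Mov$ be compact. The limit sheaves that are $\alpha$-semistable for some $\alpha\in K$ form a bounded set.
\end{thm}

From now until the end of Section~\ref{s:moduli}, $\alpha\in\Mov$ is a fixed \emph{rational} class, and $\mu$ is the $\alpha$-slope of $c$.

\subsection{Ideal bundles in families}
Call a sheaf on $X$ \emph{small} if its support has codimension at least two, and write $\cyc$ for its cycle in codimension two. Let $\cA$ be the category of sheaves whose torsion is small and whose torsion-free quotient is zero or semistable of slope $\mu$. It is closed under kernels, cokernels and extensions.

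There is a unique function $u$ on $\cA$, additive in exact sequences, such that $u(E)=[E]$ for stable reflexive $E$ and $u(S)=-\cyc S$ for small $S$. Its values are formal sums of isomorphism classes of stable reflexive sheaves and of cycles. To see this, put
\[u(F)=[F^{\vee\vee}]+\cyc\operatorname{coker}(F\to F^{\vee\vee})-\cyc\ker(F\to F^{\vee\vee})\]
when $F$ is stable modulo torsion. This is additive in exact sequences with a small outer term. Every object of $\cA$ is filtered by sheaves of these two kinds, and Schreier refinement shows that the sum of their values is independent of the filtration. For semistable $F$, the value $u(F)$ is the ideal bundle $(F^\sharp,Z_F)$.

A \emph{semistable family} over a variety $B$ is a perfect complex $P$ on $X\times B$ with two properties. First, $P$ is a vector bundle outside a closed set that meets each fibre in codimension at least two. Second, the cohomology sheaves of each derived fibre $P_b$ lie in $\cA$. We put $u(P_b)=\sum(-1)^iu(\mathcal H^i(P_b))$.

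Flat families of semistable sheaves of slope $\mu$ on $X$ are examples. So is $R\pi_*\sF$ for such a family $\sF$ on $\hX$. For a sheaf $F$ on $\hX$ we write $u(F)=u(R\pi_*F)$; note that $u(F)=u(\gr F)$.

\begin{lemma}\label{lem:decomp}
Let $P$ be a semistable family over an irreducible variety $B$.
\begin{enumerate}
\item Over a finite \'etale cover of a dense open subset of $B$ we have
\[u(P_b)=\sum_j[E_{j,b}]+\sum_km_kZ_{k,b},\]
where the $E_j$ are flat families of stable reflexive sheaves and the $Z_k$ are flat families of pairwise distinct prime cycles.
\item Let $B=T$ be a smooth curve. After a finite base change, the class of $P$ in the Grothendieck group is $\sum_j[\sE_j]$ plus a combination of sheaves with small fibres. The $\sE_j$ are reflexive, their fibres are semistable of slope $\mu$, and their general fibres are stable. If $-\sZ$ is the cycle of the remaining combination, then $u(P_t)=\sum_ju(\sE_{j,t})+\sZ_t$ for every $t\in T$.
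\end{enumerate}
\end{lemma}
\begin{proof}
For (1), spread out a Jordan--H\"older filtration of the geometric generic fibre and use openness of stability.

For (2), the complex $P$ differs from $\sG=\mathcal H^0(P)^{\vee\vee}$ by sheaves with small fibres, and the fibres of $\sG$ are semistable. After base change, extend a Jordan--H\"older filtration of the generic fibre by saturation. The quotients are $T$-flat. So every step restricts to a subsheaf of $\sG_t$ of slope $\mu$, and the fibres of the factors lie in $\cA$. Each factor is thus locally free in codimension one on every fibre. Let the $\sE_j$ be the reflexive hulls of the factors. The formula for $u(P_t)$ follows by additivity.
\end{proof}

\subsection{Determinant line bundles}
Formula \eqref{eq:delta} defines $\delta(P)$ for every perfect complex of positive rank on $X\times T$, and similarly with $X$ replaced by any other Moishezon manifold. It is unchanged by twists with line bundles from $X$. For a smooth projective curve $C\to X$, Riemann--Roch gives
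\begin{equation}\label{eq:RR}
\deg\det R\pr_{T*}(P|_{C\times T})=\nu(P)\,\chi(P_t|_C)-\delta(P)\cdot C.
\end{equation}
Restrictions of complexes are always derived.

By hard Lefschetz, smooth complete intersection curves span $N_1(\hX)$. After multiplying $\alpha$ by an integer, we can therefore choose a class $v=\sum_{i\ge0}a_i[\sO_{C_i}]\in K(\hX)$ such that
\begin{equation}\label{eq:v}
\chi(L\pi^*G\cdot v)=\mu\rk G-c_1(G)\cdot\alpha
\end{equation}
for all sheaves $G$ on $X$. Here $C_0$ is a finite set, the other $C_i$ are curves, and all are general complete intersections of very ample divisors. Note that \eqref{eq:v} vanishes on $\cA$. For a semistable family $P$ over $B$ define, using \cite{KM},
\[\lambda(P)=\det R\pr_{B*}(L\pi^*P\otimes v).\]
Scalar automorphisms of $P$ act trivially on $\lambda(P)$. By the Koszul resolution, moving the $C_i$ in their linear systems changes $\lambda$ only by an isomorphism natural in $P$. Over a projective curve, \eqref{eq:RR} gives
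\begin{equation}\label{eq:deg}
\deg\lambda(P)=\delta(P)\cdot\alpha.
\end{equation}

\begin{prop}[Uniqueness of limits]\label{prop:unique}
Let $P$ and $P'$ be semistable families over $B$ and $B'$.
\begin{enumerate}
\item The set $\{(b,b')\mid u(P_b)=u(P'_{b'})\}$ is Zariski-closed.
\item Let $B=B'$ be a smooth curve, and suppose that $P$ and $P'$ are the same family of stable bundles away from a point. Then the resulting identification of $\lambda(P)$ with $\lambda(P')$ extends to an isomorphism over that point.
\end{enumerate}
\end{prop}
\begin{proof}
Consider two reflexive families $\sE,\sE'$ over a smooth curve germ with parameter $t$. Assume that they have semistable fibres and the same generic fibre. After multiplying by a power of $t$, we have $\sE'\subset\sE$. Viewed on $X$, the sheaf $Q=\sE/\sE'$ is the cokernel of $\sE'/t^m\to\sE/t^m$ for large $m$, so it lies in $\cA$. The kernel and cokernel of $t$ on $Q$ have the same value of $u$. Hence $u(\sE_0)=u(\sE'_0)$.

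The rational map $\lambda(\sE')\dashrightarrow\lambda(\sE)$ has order $\chi(L\pi^*Q\cdot v)=0$. Small sheaves on the special fibre contribute order zero for the same reason. Together with Lemma~\ref{lem:decomp}(2), this proves (2).

The set in (1) is constructible by Lemma~\ref{lem:decomp}(1) and Noetherian induction. By Lemma~\ref{lem:decomp}(2) and the first paragraph, it is closed under specialisation along curves.
\end{proof}

\subsection{Families over a curve}
Let $\sF$ be torsion-free on $X\times T$, with a filtration $0=\sG_0\subset\dots\subset\sG_m=\sF$ whose factors $\sF_k$ are torsion-free. Put $r_k=\rk\sF_k$, $\nu_k=\nu(\sF_k)$, $\nu=\nu(\sF)$, $\beta_k=c_1(\sF_{k,t})/r_k$ and $d_k=\sum_{i\le k}r_i(\nu_i-\nu)$. Summation by parts in \eqref{eq:delta} gives
\begin{equation}\label{eq:filt}
\delta(\sF)-\sum_k\delta(\sF_k)=\sum_{k<m}(\nu_k-\nu_{k+1})\,\xi(\sG_{k,t})=-\sum_{k<m}d_k(\beta_k-\beta_{k+1}).
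\end{equation}
Write $\nu_{\max}$ for the maximal slope of $\sF$ on a general curve $\{x\}\times T$.

\begin{lemma}[Positivity]\label{lem:pos}
If the general fibre $\sF_t$ is $\alpha$-semistable, then $\delta(\sF)\cdot\alpha\ge0$. This holds on any Moishezon manifold and for any class $\alpha$ that is non-negative on effective divisors. If $\alpha\in\Mov$ and the general fibre belongs to a fixed bounded set of stable sheaves, then
\[\|\delta(\sF)\|+(\nu_{\max}-\nu)\le\kappa\,\delta(\sF)\cdot\alpha,\]
with $\kappa$ independent of $T$ and $\sF$.
\end{lemma}
\begin{proof}
Take the relative Harder--Narasimhan filtration for the projection to $X$. By Faltings' theorem \cite{Fal}, for every semistable bundle on $T$ there is a non-zero bundle $N$ such that the tensor product has no cohomology. Choose $N$ for a general restriction $\sF_k|_{\{x\}\times T}$. Then $\pr_{X*}(\sF_k\otimes N)=0$, and $R^1\pr_{X*}(\sF_k\otimes N)$ is a torsion sheaf. By Riemann--Roch its first Chern class is $(\rk N)\,\delta(\sF_k)$. So each $\delta(\sF_k)$ is effective. Both claims follow from the first equality in \eqref{eq:filt}, using \eqref{eq:norm} and \eqref{eq:margin}.
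\end{proof}

\begin{lemma}[Langton's theorem]\label{lem:langton}
A flat family of semistable sheaves on $X$ or $\hX$, over a dense open subset of a smooth projective curve $T$, extends to such a family over $T$.
\end{lemma}
\begin{proof}
Extend the reflexive hull of the family to a reflexive sheaf, and take the largest subsheaf $\sF$ that agrees with the given family. Its fibres are torsion-free. If a fibre has a torsion-free quotient $Q$ of slope $\mu(Q)$ less than the slope $\mu(\sF_t)$ of the family, replace $\sF$ by $\ker(\sF\to Q)$, as in \cite{Lan}. The fibres stay torsion-free, and $\delta(\sF)\cdot\alpha$ drops by $(\rk Q)(\mu(\sF_t)-\mu(Q))$. These positive numbers have bounded denominators, so the process stops by Lemma~\ref{lem:pos}.
\end{proof}

\section{Local coordinates at an ideal bundle}\label{s:local}
Fix a value $\upsilon=[E]+Z_0$ taken by $u$ on a semistable limit sheaf. Here $E=\bigoplus_jE_j\otimes V_j$, with pairwise non-isomorphic stable reflexive sheaves $E_j$ and vector spaces $V_j$. Put
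\[Z=Z_\pi\cup\operatorname{Sing}E\cup|Z_0|,\qquad U=X\setminus Z.\]
Families in this section are analytic. Our goal is the following.

\begin{prop}\label{prop:local}
There is a class $\cU$ of perfect complexes on $X$, closed under isomorphism and open in families, with the following properties.
\begin{enumerate}
\item It contains $R\pi_*F$ for every semistable limit sheaf $F$ with $u(F)=\upsilon$.
\item For $P\in\cU$ there is a non-zero vector $\tau(P)\in\lambda(P)$, compatible with isomorphisms and holomorphic in families.
\item There is a collection of functions on $\cU$, invariant under isomorphisms and holomorphic in families, with the following property. If $F$ is a semistable limit sheaf with $R\pi_*F\in\cU$, then they all vanish at $R\pi_*F$ if and only if $u(F)=\upsilon$.
\end{enumerate}
\end{prop}

\subsection{Extension across codimension two}
Limits of bundles have no singularities beyond those visible in $\upsilon$; compare the related results in \cite{GSTW}.

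\begin{lemma}\label{lem:sing}
If $F$ is a semistable limit sheaf with $u(F)=\upsilon$, then $\gr F|_U\cong E|_U$.
\end{lemma}
\begin{proof}
The sheaf $G=\gr F$ is a specialisation of $F$, hence a limit sheaf. So it is the fibre at $t=0$ of a flat family $\sG$ over a smooth curve, with locally free fibres for $t\neq0$. Work over $U$. There $G^{\vee\vee}=E$ is locally free and $E/G$ has codimension at least three. Therefore $\mathcal Ext^1(G,\sO)=0$.

Nakayama's lemma gives $\mathcal Ext^1(\sG,\sO)=0$. It follows that $\sG^\vee/t\sG^\vee=G^\vee$, so $\sG^\vee$ is locally free. The sheaf $\sG^{\vee\vee}/\sG$ is supported in $t=0$. Multiplication by $t$ is injective on it, because $G\to G^{\vee\vee}$ is injective. Hence it vanishes.
\end{proof}

\begin{lemma}[Pseudoconcavity]\label{lem:hartogs}
There is a compact set $K_0\subset U$ with the following properties.
\begin{enumerate}
\item Any section of a reflexive sheaf on $X$ over a connected open neighbourhood of $K_0$ extends to $X$.
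\item Each point of $U$ is interior to an embedded closed polydisc in $U$ whose distinguished boundary lies in $K_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Near any point of $X$ there are coordinates $(w,\zeta)\in\C^{n-1}\times\C$ on the closure of a cylinder $D=\{|w|<1,|\zeta|<2\}$ such that $U$ contains the shell $\{|w|\le1,\ 1\le|\zeta|\le2\}$. The set $U$ also contains a thin full cylinder $\{|w-w_0|\le\epsilon,\ |\zeta|\le2\}$. Sections of a reflexive sheaf extend to $D$ from the union of these two sets. This follows from Hartogs' theorem, as the sheaf is the kernel of a map of free sheaves on $D$.

Choose finitely many $D_i$ such that the smaller cylinders $D_i'=\{|w|<\frac12,|\zeta|<1\}$ cover $X$. Only finitely many components of $D_i\cap D_k$ meet $\overline{D'_i}\cap\overline{D'_k}$. Pick a point of $U$ in each, and join it to the two shells by paths in $D_i\cap U$ and $D_k\cap U$. Let $K_0$ be the union of all shells, thin cylinders and paths. The extensions to the $D_i$ agree with the given section along the paths, so they glue over the $D'_i$. This proves (1).

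For (2), a general line through a point of $D_i'\cap U$, almost parallel to the $\zeta$-axis, misses $Z\cap\overline{D_i}$. Thicken its disc $|\zeta|\le\frac32$ to a polydisc.
\end{proof}

\subsection{Markings}\label{ss:mark}
A \emph{patch} is a holomorphic map $\iota\colon R\to U$, defined near a product $R$ of closed discs and at most one closed annulus. Suppose that finitely many patches are given. They will be specified in Section~\ref{ss:theta}, in terms of $E$ and $Z$ alone. Add finitely many polydiscs as in Lemma~\ref{lem:hartogs}(2), with connected union, whose interiors cover a connected compact set containing $K_0$ and the images of the given patches. Denote all the patches by $\iota_i\colon R_i\to U$.

An \emph{edge} is a triple $(i,k,\Sigma)$, where $R_k$ is one of the added polydiscs and $\Sigma$ is a closed ball that $\iota_i$ maps into the interior of $R_k$. The ball lies either in the distinguished boundary of $R_i$ or in its interior. Choose finitely many edges with the following two properties.
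\begin{itemize}
\item[(a)] The interiors of the boundary balls cover every distinguished boundary.
\item[(b)] Let $\mathcal H$ be reflexive on $X$ and locally free near the patches. Sections of the $\iota_i^*\mathcal H$ that agree along all edges come from a global section.
\end{itemize}
For (b), shrink the interiors of the polydiscs slightly, keeping their union connected. Put an interior edge in each of the finitely many components of an overlap that meet both shrunken polydiscs, and one in each given patch. Then apply Lemma~\ref{lem:hartogs}(1) and the identity theorem.

Fix a large integer $s$. Let $\mathbf A_i$ be the closure of the sections of $\iota_i^*\mathcal End\,E$ holomorphic near $R_i$, in the Sobolev space $H^s$ of the distinguished boundary. Its elements are continuous on $R_i$ and holomorphic inside. Put
\[\mathbf A=\bigoplus_i\mathbf A_i,\qquad\mathbf D=\bigoplus_{(i,k,\Sigma)}H^s(\Sigma,\iota_i^*\mathcal End\,E),\qquad d(a)=(a_k-a_i)_{(i,k,\Sigma)}.\]
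Both are Hilbert spaces with continuous multiplication. By (b), the kernel of $d$ is $\mathfrak g=\End E=\prod_j\End V_j$. By (a), $\|a\|$ is bounded by a multiple of $\|da\|$ plus the norms of the $a_k$ on compact subsets of the interiors. Restriction to these subsets is a compact operator, so $d$ has closed range.

Choose the norms invariant under left and right multiplication by the unitary group of $\mathfrak g$. The orthogonal decompositions
\[\mathbf A=\mathfrak g\oplus\mathbf A',\qquad\mathbf D=d\mathbf A\oplus\mathbf B\]
are then decompositions of $\mathfrak g$-bimodules, and $d\colon\mathbf A'\to d\mathbf A$ is invertible.

Fix a small $\epsilon>0$. Let $P$ be a perfect complex on $X$ that is a vector bundle near the images of the patches. A \emph{marking} of $P$ is a system of isomorphisms $\varphi_i\colon\iota_i^*E\to\iota_i^*P$, of the same regularity as $\mathbf A_i$, such that
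\[b=(\varphi_i^{-1}\varphi_k-1)_{(i,k,\Sigma)}\in\mathbf B\qquad\text{and}\qquad\|b\|<\epsilon.\]

\begin{lemma}[Slice]\label{lem:slice}
Any two markings of $P$ differ by an element of $\operatorname{Aut}E$. In a family, a marking of one fibre extends holomorphically to the nearby fibres.
\end{lemma}
\begin{proof}
Two markings differ by some $a=g+a'\in\mathfrak g\oplus\mathbf A'$ with $a_i(1+b')=(1+b)a_k$. This equation reads
\[da'+(bg-gb')+(ba'_k-a'_ib')=0.\]
The middle term lies in $\mathbf B$. Projection to $d\mathbf A$ gives $\|a'\|\le\kappa\epsilon\|a'\|$, so $a'=0$.

In a family, the $\varphi_i$ extend holomorphically to nearby fibres, because the $R_i$ are Stein compacta. We correct them by $1+a'$ with $a'\in\mathbf A'$. The $d\mathbf A$-component of the corrected transition data has derivative $d+O(\epsilon)$ in $a'$. The implicit function theorem therefore applies.
\end{proof}

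\subsection{Theta functions}\label{ss:theta}
Let $\DD$ be a closed disc centred at $0$. Suppose that a perfect complex near $\DD$ is acyclic along $\partial\DD$. The inverse of its determinant has a canonical meromorphic section $\theta$. There is a unique factorisation
\begin{equation}\label{eq:factor}
\theta=p\cdot\theta_0,
\end{equation}
where $\theta_0$ is a nowhere vanishing holomorphic section on $\DD$, and $p$ is a quotient of monic polynomials with zeros inside $\DD$. In a trivialisation, one finds it by splitting the Laurent series of $\log(z^{-m}\theta)$ on $\partial\DD$ into its negative and non-negative parts, where $m$ is the winding number. So $\theta_0$ and $p|_{\partial\DD}$ depend holomorphically on parameters. We use this in two ways.

\subsubsection*{Lines}
Let $x\in X$. Choose coordinates $(w,\zeta)$ centred at $x$ such that the disc $\{w=0,|\zeta|\le2\}$ meets $Z$ at most in $x$. For $q=(w,a)$ in a small closed polydisc $Q_0\subset\C^{2n-2}$, put $f_q(\zeta)=(w+\zeta a,\zeta)$. This defines a patch on $Q_0\times\{1\le|\zeta|\le2\}$.

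Choose frames of the $E_j$ on this patch. Use them to glue $Lf_q^*E_j$ to the trivial bundle on the exterior of the unit disc in $\PP^1$. We can change the frames by loops in $\zeta$ so that the glued bundles are sums of copies of $\sO(-1)$ for one $q$ whose disc misses $Z$. Then, for $q$ outside a proper analytic subset, the disc misses $Z$ and the glued bundles are acyclic. After a linear change of coordinates, we find a polydisc $Q=Q'\times\DD$ around $0$, inside the interior of $Q_0$, such that $Q'\times\partial\DD$ avoids this subset. The unit discs of the $f_q$, for $q$ in the interior of $Q$, sweep out a neighbourhood of $x$. We keep finitely many points $x$ whose neighbourhoods cover $X$.

Now let $P$ be marked. The marking and the frames allow us to glue $Lf_q^*P$ to the trivial bundle $\bigoplus_j\sO^{\rk E_j}\otimes V_j$ in the same way. Taking cohomology on $\PP^1$ gives a perfect complex on $Q$. By Lemma~\ref{lem:slice}, it is independent of the marking up to isomorphism. If it is acyclic on $Q'\times\partial\DD$, then \eqref{eq:factor} gives a function $p_x(P)$ on $Q'\times\partial\DD$. This function and the divisor of $\theta$ on $Q$ determine each other.

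\subsubsection*{The curves $C_i$}
Move the $C_i$ in their linear systems so that $\pi(C_0)\subset U$ and no curve maps into $Z$. Let $C$ be one of the curves and $f=\pi|_C$. Choose disjoint closed discs $\Delta_0,\dots,\Delta_l\subset C$ such that $f(\Delta_0)\subset U$, while the others are centred at the points of $f^{-1}(Z)$ and map into coordinate charts.

On $\Delta_i$, $i\ge1$, put $f_z=f+za_i$ with $a_i\in\C^n$ general. For $z$ in a small closed disc $\DD_0$, the map $f_z$ sends a boundary annulus $\mathbb A_i$ into $U$. For all but finitely many $z$ it sends the whole of $\Delta_i$ into $U$. We take $\Delta_0$ and the $\DD_0\times\mathbb A_i$ as patches, and choose frames of the $E_j$ on them.

A marking of $P$ now identifies $f_z^*P$ with $f^*P$ over $\mathbb A_i$. Glue the complexes $Lf_z^*P$ on the $\Delta_i$ to $f^*P$ on the rest of $C$. Then cut along a circle around the centre of $\Delta_0$, and glue again by a loop $\bigoplus_j\gamma_j(z,\zeta)\otimes\mathrm{id}_{V_j}$. Call the result $P^z$. All these gluing maps commute with $\operatorname{Aut}E$, so $P^z$ does not depend on the marking.

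We choose the loops as follows. Let $\chi_j=\chi(Lf^*E_j)$, and put $\gamma_j(0,\zeta)=\operatorname{diag}(\zeta^{\chi_j},1,\dots,1)$, with the convention that this lowers the Euler characteristic by $\chi_j$. Fix $z_1\ne0$ for which all the discs miss $Z$. Vector bundles on open Riemann surfaces are trivial. Hence, at $z_1$, every bundle on $C$ of rank $\rk E_j$ and Euler characteristic zero arises from $E_j$ by a loop homotopic to $\gamma_j(0,\cdot)$. Choose an acyclic bundle, and write its loop as $\gamma_j(0,\cdot)\prod_k\exp(\eta_k)$. Put
\[\gamma_j(z,\cdot)=\gamma_j(0,\cdot)\prod_k\exp(z\eta_k/z_1).\]
Then $E^z$ is acyclic for general $z$. Choose a smaller disc $\DD\subset\DD_0$ such that, for $z\in\partial\DD$, the discs miss $Z$ and $E^z$ is acyclic. Finally, add a small disc through each point of $\pi(C_0)$ as a patch.

\subsection{Proof of Proposition~\ref{prop:local}}
Apply Section~\ref{ss:mark} to all these patches. Let $\cU$ consist of the complexes that admit a marking and whose glued complexes are acyclic over all the sets $Q'\times\partial\DD$ and $\partial\DD$. This condition is open by Lemma~\ref{lem:slice}.

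\subsubsection*{Proof of (1)}
By Lemma~\ref{lem:sing}, $R\pi_*\gr F$ agrees with $E$ on $U$. So it lies in $\cU$, with $b=0$. There is a flat family over $\C$ with fibre $\gr F$ at $0$ and fibre $F$ elsewhere. By openness, $R\pi_*F\in\cU$.

\subsubsection*{Proof of (2)}
For each curve $C$, the value at $z=0$ of $\theta_0$ in \eqref{eq:factor} trivialises $\det R\Gamma(C,P^0)$, independently of the marking. The complex $P^0$ is a modification of $Lf^*P$ at the centre of $\Delta_0$. The marking identifies their difference with $\sum_j\chi_j[V_j]$, and so it gives a basis of $\det R\Gamma(C,Lf^*P)$. Changing the marking by $(g_j)\in\prod\mathrm{GL}(V_j)$ multiplies this basis by $\prod_j(\det g_j)^{\chi_j}$. For the finite set $C_0$ the analogous statement is immediate.

We obtain a basis $\tau(P)$ of $\lambda(P)$. A change of marking multiplies it by $\prod_j(\det g_j)^{\chi(L\pi^*E_j\cdot v)}$, which equals $1$ by \eqref{eq:v}.

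\subsubsection*{Proof of (3)}
Put $V=\bigoplus V_j$. Our first functions are the traces
\[\operatorname{tr}\bigl(\ell_1(b)\cdots\ell_m(b)\bigr),\qquad m\ge1,\]
where the $\ell_i\colon\mathbf B\to\End V$ are continuous maps of $\mathfrak g$-bimodules. They are well defined and holomorphic by Lemma~\ref{lem:slice}. If $u(F)=\upsilon$, they vanish at $R\pi_*F$, by continuity along the degeneration to $\gr F$.

Conversely, suppose that they vanish at $P=R\pi_*F\in\cU$. Then the matrices $\ell(b)$ generate a nilpotent algebra, stable under multiplication by $\mathfrak g$. The maps $\ell$ separate the points of $\mathbf B$. Hence $b$ is strictly triangular for a complete flag of graded subspaces of $V$.

Let $e\in V_j$ span the first step of the flag. The maps $\varphi_i|_{E_j\otimes e}$ agree along all edges. By property (b), they come from a homomorphism $E_j\to\mathcal H^0(P)^{\vee\vee}$. It is injective, and it is a subbundle on the patches. Its cokernel lies in $\cA$ and inherits trivialisations with strictly triangular transition data. By induction, $P$ is obtained from the summands of $E$ by extensions compatible with the marking, up to small sheaves supported away from the patches. In particular,
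\[u(P)=[E]+Z'\]
for some cycle $Z'$.

Consider one of our families of lines, and let $\inc(Z')$ be the push-forward to $Q$ of the pull-back of $Z'$ under the submersion $(q,\zeta)\mapsto f_q(\zeta)$. The divisor of $\theta$ is additive in exact sequences. A small sheaf $S$ supported away from the patch contributes $-\inc(\cyc S)$. Therefore
\begin{equation}\label{eq:inc}
\operatorname{div}\theta_P=\operatorname{div}\theta_E+\inc(Z').
\end{equation}
A general line through a point of a subset of codimension two meets the subset nowhere else. So $\inc$ is injective on cycles in the neighbourhood swept out by the lines.

By \eqref{eq:inc}, the function $p_x(R\pi_*F)$ is the same for all $F$ with $u(F)=\upsilon$; call it $p_x^0$. Add all the values of the functions $p_x-p_x^0$ to our collection. When the traces vanish, these new functions vanish exactly if $Z'=Z_0$, because the neighbourhoods cover $X$.\qed

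\section{Semiampleness of determinant line bundles}\label{s:semiample}
\subsection{Setup}
A \emph{complete family} consists of a projective manifold $Y$, a finite Zariski-open cover $(Y_a)$, and flat families $\sF_a$ of semistable sheaves on $\hX$ over the $Y_a$. Over a dense open subset $Y^\circ\subset\bigcap Y_a$, all the $\sF_a$ must be identified with the pull-back of one family of stable bundles of class $c$ on $X$.

All fibres are then limit sheaves. By Proposition~\ref{prop:unique}(1), the value $u(y)=u(\sF_{a,y})$ is independent of $a$, and the relation $u(y)=u(y')$ is Zariski-closed. The line bundles $\lambda(R\pi_*\sF_a)$ are identified over $Y^\circ$. By Proposition~\ref{prop:unique}(2), these identifications have no zeros or poles along divisors. So they glue to a line bundle $\lambda$ on $Y$.

\begin{thm}[Semiampleness]\label{thm:semiample}
For every complete family, $\lambda$ is the pull-back of an ample line bundle under a morphism $g\colon Y\to\overline Y$ onto a normal projective variety. The fibres of $g$ are the connected components of the fibres of $u$.
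\end{thm}

For a value $\upsilon$ of $u$, let $Y_\upsilon$ be the set of $y$ such that $R\pi_*\sF_{a,y}\in\cU$ for some $a$. It is an open neighbourhood of $u^{-1}(\upsilon)$ in the classical topology. The functions and the section $\tau$ of Proposition~\ref{prop:local}, formed with different $a$, agree on $Y^\circ$. By continuity they glue over $Y_\upsilon$. Thus $\lambda$ is trivial on $Y_\upsilon$, and $u^{-1}(\upsilon)$ is the zero set of a collection of holomorphic functions on $Y_\upsilon$.

\begin{lemma}\label{lem:curve}
Let $T\to Y$ be a smooth projective curve whose image meets $Y_a$. Let $\sF_T$ be an extension of the pull-back of $\sF_a$ as in Lemma~\ref{lem:langton}. Then $\lambda|_T\cong\lambda(R\pi_*\sF_T)$. In particular, $\lambda$ is nef.
\end{lemma}
\begin{proof}
Let $t\in T$ map to $y\in Y_b$. By Proposition~\ref{prop:unique}(1), we have $u(\sF_{T,t})=u(y)=:\upsilon$. Both $\sF_{T,t}$ and $\sF_{b,y}$ are limit sheaves. So the section $\tau$ for $\upsilon$ trivialises both line bundles near $t$. Their identification over the preimage of $Y_a$ respects $\tau$, and therefore extends over $t$. Nefness follows from \eqref{eq:deg} and Lemma~\ref{lem:pos}.
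\end{proof}

Decompose $R\pi_*\sF_T$ as in Lemma~\ref{lem:decomp}(2), after a finite base change. All the $\sE_j$ have fibres of slope $\mu$, so
\begin{equation}\label{eq:sum}
\lambda\cdot T=\sum_j\delta(\sE_j)\cdot\alpha+(\pr_{X*}\sZ)\cdot\alpha.
\end{equation}

\subsection{Passing to the projective model}
Let $(E_w)_{w\in W}$ be a flat family of stable reflexive sheaves on $X$ over an irreducible variety, which we shrink freely. A \emph{test curve} is a smooth projective curve $T$ with a rational map to $W$, together with a reflexive extension $\sE$ of the induced family to $X\times T$.

\begin{lemma}\label{lem:blowup}
There are finitely many flat families $(F_w^{(k)})_{w\in W}$ of reflexive sheaves on $\hX$, equal to $E_w$ over $X\setminus Z_\pi$, with the following property. For every test curve there are an index $k$ and a reflexive extension $\sF$ of $F^{(k)}$ to $\hX\times T$ such that $\sF$ agrees with $\sE$ over $X\setminus Z_\pi$ and $\pi^*\delta(\sE)-\delta(\sF)$ is effective.
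\end{lemma}
\begin{proof}
Stability will not be used, so by induction we may treat a single blow-up. Let $D$ be its exceptional divisor, $\PP\subset D$ a general fibre, and $\ell\subset\PP$ a line. All constructions are made over the generic point of $W$ and then spread out.

Take a reflexive extension $F$ of $E$ across $D$. Let $G_1\subset\dots\subset G_m=F|_D$ be the relative Harder--Narasimhan filtration over the centre, with slopes $\mu_1>\dots>\mu_m$ on $\PP$. Put
\[F^{(k)}=\ker(F\to F|_D/G_k),\qquad 1\le k\le m.\]
These sheaves are reflexive. The restriction $F^{(1)}|_D$ is an extension of $G_1$ by $(F|_D/G_1)(-D)$. If $\mu_1-\mu_m>1$, the difference of the extreme slopes is therefore strictly smaller for $F^{(1)}$ than for $F$. The slopes have bounded denominators, so we can choose $F$ with $\mu_1-\mu_m\le1$. This is the optimal extension of \cite{CS}.

Given a test curve, let $\sF$ be the reflexive extension of $F$ that agrees with $\sE$ away from $D$. Extend the filtration to $D\times T$ by saturation, and form $\sF^{(k)}$ in the same way. Then $\delta(\sF^{(k)})=\pi^*\delta(\sE)+e_kD$ for some numbers $e_k$. Let $d_k$ be as in \eqref{eq:filt} for the filtration on $\PP\times T$; in particular $d_m=0$. A direct computation with \eqref{eq:delta} gives $e_k=e_m-d_k$.

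Apply Lemma~\ref{lem:pos} on $\PP$ to the factors, and use the second expression in \eqref{eq:filt}. This gives
\[e_m=-\delta(\sF)\cdot\ell\le\sum_{k<m}(\mu_k-\mu_{k+1})\,d_k\le\max_kd_k.\]
The last inequality holds because $\mu_1-\mu_m\le1$ and $d_m=0$. Hence $e_k\le0$ for some $k$.
\end{proof}

\subsection{The degree inequality}
Let $\Pi$ be an irreducible variety. We say that a finite collection $\Psi$ of rational functions on $W\times\Pi$ is \emph{separating} if the following holds for general $p\in\Pi$: for $w,w'$ in a dense open subset of $W$, the equality $\Psi(w,p)=\Psi(w',p)$ implies $E_w\cong E_{w'}$. Write $\deg_T\Psi$ for the largest degree of these functions on $T\times\{p\}$, with $p$ general.

\begin{prop}\label{prop:height}
After shrinking $W$, there are finitely many separating collections $\Psi_k$ and a constant $\kappa$ such that every test curve satisfies
\[\min_k\deg_T\Psi_k\le\kappa\,\delta(\sE)\cdot\alpha.\]
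\end{prop}
\begin{proof}
We construct one collection for each family $F=F^{(k)}$ of Lemma~\ref{lem:blowup}.

\subsubsection*{Step 1: the functions}
Let $\Pi_1$ parametrise smooth complete intersection curves in $\hX$ of sufficiently high multidegree. For a general curve $C$, homomorphisms $F_w|_C\to F_{w'}|_C$ lift to $\hX$. This is the Enriques--Severi lemma for the bounded family of reflexive sheaves $\mathcal Hom(F_w,F_{w'})$, as in \cite[Sect.~5.1]{GT}. So non-isomorphic members have non-isomorphic restrictions to a general curve. Put $\Pi=\Pi_1^{2\dim W+1}$. By a dimension count, restriction to a general tuple of curves distinguishes all isomorphism classes.

Fix large integers $m$ and $l$, and put $S=H^0(\hX,lH)$. For general $(w,C)$, the sheaf $F_w|_C$ is determined by the surjection
\[H^0(F_w|_C(m))\otimes S\longrightarrow H^0(F_w|_C(m+l)).\]
Identify the first factor with a fixed space $V$, and let $q$ be the dimension of the target. We obtain a $\mathrm{GL}(V)$-orbit in the Grassmannian of $q$-dimensional quotients of $V\otimes S$. Let $\Xi$ be the closure of the union of these orbits; it is irreducible. By Rosenlicht's theorem \cite{Ros}, finitely many invariant rational functions $\phi$ separate the orbits in a dense open subset of $\Xi$. Evaluating them on the curves of a tuple gives a separating collection.

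\subsubsection*{Step 2: the estimate}
Consider a test curve for which Lemma~\ref{lem:blowup} selects this $k$, and let $\sF$ be the extension. Its singular set has codimension at least three. So $\sF$ is locally free along $C\times T$ for general $C$. Let $\sV$ and $\sV'$ be the direct images on $T$ of $\sF|_{C\times T}(m)$ and $\sF|_{C\times T}(m+l)$.

Evaluation at sufficiently many general points of $C$ shows that $\sV$ and $\sV'$ have maximal slope at most $\nu_{\max}$. The first higher direct image is torsion, so \eqref{eq:RR} gives
\[\deg\sV\ge\nu\rk\sV-\delta(\sF)\cdot C\ge\nu\rk\sV-\pi^*\delta(\sE)\cdot C.\]
By Lemma~\ref{lem:pos}, it follows that
\begin{equation}\label{eq:slopes}
\mu_{\max}(\sV')-\mu_{\min}(\sV)\le\kappa\,\delta(\sE)\cdot\alpha.
\end{equation}

Let $R$ be the homogeneous coordinate ring of $\Xi$ in the Pl\"ucker embedding. For some $e$, the $\mathrm{GL}(V)$-module $I=\{h\in R_e\mid\phi h\in R_e\}$ is non-zero. By complete reducibility, the maps $h\mapsto h$ and $h\mapsto\phi h$ lift to equivariant maps $I\to\operatorname{Sym}^e\bigwedge^q(V\otimes S)$. They induce two maps
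\[I(\sV)\longrightarrow(\det\sV')^{\otimes e}\]
on $T$, whose ratio is $\phi$. After shrinking $W$, the first is non-zero; let the line bundle $J$ be its image. Since $I$ is a polynomial representation of degree $eq$, we have $\deg J\ge eq\,\mu_{\min}(\sV)$. The function $\phi$ is a ratio of two sections of $(\det\sV')^{\otimes e}\otimes J^{-1}$. Its degree is therefore at most $eq$ times the left side of \eqref{eq:slopes}.
\end{proof}

\begin{prop}[Bigness]\label{prop:big}
Let $W\subset Y$ be an irreducible subvariety of positive dimension. If $u$ has finite fibres on a dense open subset of $W$, then $\lambda^{\dim W}\cdot W>0$.
\end{prop}
\begin{proof}
Replace $W$ by a smooth projective model of the cover in Lemma~\ref{lem:decomp}(1), and let $A$ be ample on $W$. Consider curves $T$ that meet a sufficiently small dense open subset. We show that all terms of \eqref{eq:sum} are non-negative and control degrees on $T$. For the sheaves this is Lemma~\ref{lem:pos} and Proposition~\ref{prop:height}.

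A constant family of cycles $Z_k$ contributes zero. If $Z_k$ is not constant, its general member is not contained in $Z_\pi$. Outside $Z_\pi$ the cycle part of $u$ is effective, so $m_k>0$. The strict transforms of the $Z_{k,w}$ define a rational map from $W$ to a Chow variety of $\hX$. Its degree on $T$ is the $H$-degree of the divisor swept out by these strict transforms. That divisor has no exceptional components. By \eqref{eq:norm}, the degree is bounded by a multiple of the corresponding term in \eqref{eq:sum}.

Choose one separating collection for each $E_j$, and add the Chow coordinates. There are finitely many such choices $\Psi$. For each $T$, one of them satisfies $\deg_T\Psi\le\kappa\,\lambda\cdot T$. By hypothesis, each choice is generically finite on $W$ for general values of the auxiliary parameters. So every rational function on $W$ is algebraic over the field generated by $\Psi$ and those parameters. Applying this to projective coordinates on $W$ gives $A\cdot T\le\kappa\deg_T\Psi$.

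Hence $(\kappa\lambda-A)\cdot T\ge0$ for all curves meeting a fixed dense open set. A class that is non-negative on all covering families of curves is pseudoeffective \cite{BDPP}. So $\lambda|_W$ is big. It is nef by Lemma~\ref{lem:curve}, and the claim follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:semiample}}
Fix $\upsilon$, and choose an open set $\Omega\Subset Y_\upsilon$ containing $u^{-1}(\upsilon)$. Finitely many of our functions give a map $\psi$ to some $\C^m$ whose zero set near $\overline\Omega$ is $u^{-1}(\upsilon)$. For a small ball $\beta$ around $0$, the map
\[\psi\colon\Omega'=\Omega\cap\psi^{-1}(\beta)\longrightarrow\beta\]
is proper. These sets $\Omega'$ form a neighbourhood basis of $u^{-1}(\upsilon)$. The relation $u(y)=u(y')$ is closed and $Y$ is compact. So we may assume that every fibre of $u$ that meets $\Omega'$ lies in $\Omega$.

A connected component of such a fibre is a compact analytic set, so $\psi$ is constant on it. Conversely, a fibre of $\psi|_{\Omega'}$ is projective, and $\lambda$ is trivial on it. By Proposition~\ref{prop:big}, $u$ is constant on each irreducible curve in this fibre, hence on each connected component. Thus, on $\Omega'$, the fibres of $u$ and of $\psi$ have the same connected components.

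The Stein factorisations of these maps therefore glue. We obtain a proper holomorphic map $g\colon Y\to\overline Y$ with $g_*\sO_Y=\sO_{\overline Y}$ and with the required fibres. The space $\overline Y$ is normal. It is Hausdorff, because two points with the same value of $u$ lie in one chart, while different values have disjoint neighbourhoods $\Omega'$.

Since $\lambda$ is trivial on each $\Omega'$, it is the pull-back of a line bundle $L$ on $\overline Y$. As an image of $Y$, the space $\overline Y$ is Moishezon. Every irreducible subspace $W'\subset\overline Y$ is the generically finite image of a subvariety of $Y$. Each fibre of $u$ has only finitely many components, so Proposition~\ref{prop:big} applies to that subvariety. It gives $L^{\dim W'}\cdot W'>0$ whenever $\dim W'>0$. By the Nakai--Moishezon criterion for proper algebraic spaces \cite[Thm.~3.11]{Kol}, $L$ is ample.\qed

\section{A projective compactification}\label{s:moduli}
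Stable bundles of class $c$ form an open subspace of the algebraic space of simple sheaves on $X$. This subspace is of finite type by Theorem~\ref{thm:bounded}, and separated by Proposition~\ref{prop:unique}. Let $N$ be a connected component of its normalisation $M_\alpha$.

\subsection{Existence of complete families}
\begin{prop}\label{prop:Y}
There is a complete family $Y$ whose classifying map $Y\dashrightarrow N$ is generically a Galois cover, and on which the Galois group $\Gamma$ acts regularly.
\end{prop}
\begin{proof}
By Theorem~\ref{thm:bounded}, there is an open subset $S$ of a Quot scheme on $\hX$ that parametrises semistable sheaves and contains all semistable limit sheaves, with all bases of sections of a fixed high twist. Let $N'\to N$ be a generically finite dominant map from a variety carrying a family of stable bundles. The pairs in $N'\times S$ that give isomorphic sheaves on $\hX$ form a constructible set.

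Consider the following statement about an algebraically closed valued field $\mathbb K\supset\C$, trivially valued on $\C$, with valuation ring $\mathfrak o$: every point of $N'(\mathbb K)$ gives the same sheaf as some point of $S(\mathfrak o)$. By Lemma~\ref{lem:langton}, it holds for the algebraic closure of $\C(t)$ with a $t$-adic valuation. It is a first-order statement with parameters in $\C$. Algebraically closed non-trivially valued fields admit elimination of quantifiers \cite{Rob}. So the statement holds in all of them, and it is obvious for the trivial valuation.

Take for $\mathbb K$ the algebraic closure of $\C(N)$, and apply this to the generic point of $N'$. A point of $S(\mathbb K)$ is integral on an open subset of the Zariski--Riemann space of $\mathbb K/\C$. This space is quasi-compact. So there are finitely many points $s_a\in S(\mathbb K)$, all giving the generic sheaf, such that at each valuation one of them is integral.

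These points and the isomorphisms are defined over a finite Galois extension of $\C(N)$. Choose an equivariant smooth projective model $Y$ of this field on which each $s_a$ is a morphism to the Quot scheme. The sets $Y_a=s_a^{-1}(S)$ cover $Y$, and the universal quotient provides the $\sF_a$.
\end{proof}

\subsection{Proof of the Main Theorem for rational classes}
The function $u$ is $\Gamma$-invariant on a dense open subset of $Y$. By Proposition~\ref{prop:unique}(1), it is invariant everywhere. So $\Gamma$ acts on $\overline Y$, and we define
\[\overline N=\overline Y/\Gamma,\qquad\overline M_\alpha=\coprod_N\overline N.\]
This is a normal projective variety. The function $u$ descends to it and has finite fibres. The map $g$ is birational, because $u$ distinguishes stable bundles. Hence $\overline N$ is birational to $N$.

Suppose that $P$ is a semistable family over an irreducible normal variety $B$, and that $\Phi\colon B\dashrightarrow\overline N$ satisfies $u(\Phi(b))=u(P_b)$ on a dense open set. The same equality holds on the closure of the graph, by Proposition~\ref{prop:unique}(1). That closure is therefore finite and birational over $B$. So $\Phi$ is a morphism, and $u\circ\Phi=u(P)$ everywhere.

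Applied to \'etale charts of $N$, this gives a quasi-finite birational morphism $N\to\overline N$. It is an open immersion by Zariski's Main Theorem. Applied to the families in the Main Theorem, it gives the extension in (1), and it gives (2). Each point of $\overline N$ lies on a curve meeting $N$. A finite cover of this curve carries a family of semistable sheaves on $X$, by Lemma~\ref{lem:langton}. This completes (1), and shows that the values of $u$ are ideal bundles.

Let $T\to Y$ be a curve whose image in $\overline N$ meets $N$. By \eqref{eq:sum} and Proposition~\ref{prop:unique}(2), we have $\lambda\cdot T=\delta(\sE)\cdot\alpha$ for any semistable extension $\sE$ of the corresponding family of bundles. Such curves span $N_1(Y)$. So the numerical class of $L$ is $\Gamma$-invariant, and it descends to an ample class $L_\alpha$ satisfying (3).

Finally, let $\overline N'$ be another compactification with (1) and (2). Testing with curves, we see that the closure of $N$ in $\overline N\times\overline N'$ consists of pairs with equal values of $u$. It is thus finite and birational over both factors. Hence $\overline N\cong\overline N'$.\qed

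\section{Boundedness and wall-crossing}\label{s:walls}
\subsection{Approximating a movable class}
That a class in $\Mov$ is a positive product is due, for projective $X$, to Lehmann and Xiao \cite{LX}. We need an approximation that is uniform on all birational models.

\begin{prop}\label{prop:approx}
Let $K\subset\Mov$ be compact. There is a constant $\kappa$ with the following property. For all $\alpha\in K$ and $\epsilon>0$, there are a birational morphism $\rho\colon X'\to\hX$ from a projective manifold and an ample rational class $A$ on $X'$ such that
\begin{enumerate}
\item $A^n\ge1/\kappa$, and $\kappa\rho^*H-A$ is pseudoeffective;
\item $|A^{n-1}\cdot D-D\cdot\alpha|\le\epsilon\,D\cdot\alpha$ for every nef class $D$ on every projective manifold mapping birationally to $X'$.
\end{enumerate}
\end{prop}
\begin{proof}
We suppress pull-backs. Let $L$ maximise the volume on the compact set of pseudoeffective classes on $X$ of $\alpha$-degree one. Then $L$ is big. On any projective model, the volume is differentiable on the big cone \cite[Thm.~A]{BFJ}. Its derivative at $L$ vanishes on exceptional divisors, since adding them does not change the volume. On $N^1(X)$ the derivative is proportional to $\alpha$, by maximality. After rescaling $L$, we therefore have
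\begin{equation}\label{eq:diff}
\frac d{dt}\Big|_{t=0}\vol(L+tD)=n\,D\cdot\alpha
\end{equation}
on every model. In particular, $\vol L=L\cdot\alpha$. The ratio $\vol L/(L\cdot\alpha)^n$ is bounded below by maximality and above by \eqref{eq:norm}, uniformly for $\alpha\in K$. So $L$ is bounded and $\vol L$ is bounded away from zero.

Let $\eta>0$ be small. By Fujita approximation \cite[Thm.~11.4.4]{Laz}, some model carries an ample rational class $A$ with $L-A$ pseudoeffective and $A^n\ge\vol L-\eta$. This gives (1).

Let $B$ be a second class with these properties, and work on a common model. All products $A^iB^{n-i}$ are at least $\vol L-\eta$, by the Khovanskii--Teissier inequalities. Since $((A+B)/2)^n\le\vol L$, they all equal $\vol L+O(\eta)$.

Consider the form $\langle x,y\rangle=x\cdot y\cdot A^iB^{n-2-i}$. Both $\langle B-A,A\rangle$ and $\langle B-A,B-A\rangle$ are $O(\eta)$, and $\langle D,D\rangle\ge0$ for nef $D$. By the Hodge index theorem, the form is negative semidefinite on $A^\perp$. The Cauchy--Schwarz inequality on $A^\perp$ gives
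\[|\langle B-A,D\rangle|\le\kappa\sqrt\eta\,\langle A,D\rangle.\]
Using this for all $i$, we find
\[B^{n-1}\cdot D=(1+O(\sqrt\eta))\,A^{n-1}\cdot D,\]
uniformly in $B$ and $D$.

Now fix $D$. For $t>0$ we have $\vol(L\pm tD)\ge B^n\pm ntB^{n-1}\cdot D$; for the minus sign this is Siu's inequality \cite[Thm.~2.2.15]{Laz}. By \eqref{eq:diff}, it follows that $B^{n-1}\cdot D\to D\cdot\alpha$ as $B^n\to\vol L$. This proves (2).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:bounded}}\label{ss:bounded}
Let $F$ be an $\alpha$-semistable limit sheaf, of slope $\mu$. It is the special fibre of a flat family $\sF$ over a smooth curve whose other fibres are bundles. Take $(X',A)$ as in Proposition~\ref{prop:approx}, with $\epsilon$ to be chosen depending on $F$. The special fibre $F'$ of $(\rho^*\sF)^{\vee\vee}$ is torsion-free, and its Chern character is the pull-back of $c$. For a product $\gamma$ of $n-1$ ample classes on $X'$, put
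\[m(\gamma)=\max_{G\subset F'}\bigl(-\xi(G)\cdot\gamma\bigr)\ge0.\]

\subsubsection*{Step 1: $m(A^{n-1})\le1$ for small $\epsilon$}
Choose $l$ such that $F(lH)$ is globally generated. Let $Q'$ be a torsion-free quotient of $F'$ of rank $q$, and let $Q$ be the corresponding torsion-free quotient of $F$. The sections of $F(lH)$ define a linear system in the class $c_1(Q')+qlH$. Its moving part is a nef class $D$ on a higher model. The system has no fixed components on $\hX$, so
\[D\cdot\alpha=(c_1(Q)+qlH)\cdot\alpha\ge q(\mu+lH\cdot\alpha).\]
Proposition~\ref{prop:approx}(2) gives
\[(c_1(Q')+qlH)\cdot A^{n-1}\ge(1-\epsilon)\,q\,(\mu+lH\cdot\alpha).\]
It also gives $H\cdot A^{n-1}=H\cdot\alpha+O(\epsilon)$ and $c_1(F')\cdot A^{n-1}=r\mu+O(\epsilon)$. The errors are independent of $Q'$, which proves the claim.

\subsubsection*{Step 2: moving the polarisation}
From now on, constants depend only on $K$ and $c$. Put $H_s=\rho^*H+sA$ for rational $s\in(0,1]$. By Proposition~\ref{prop:approx}(1) and the Khovanskii--Teissier inequalities, all products $A^iH_s^{n-i}$ lie in a fixed interval $[1/\kappa,\kappa]$.

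Let $\Omega=A^iH_s^{n-2-i}$ and $h_t=(1-t)A+tH_s$ for rational $t\in[0,1]$, and put $m(t)=m(h_t\Omega)$. The discriminant $\Delta=c_1^2-2r\ch_2$ of $F'$ is pulled back from a fixed class, so $|\Delta\cdot\Omega|\le\kappa$.

Let $F_k$ be the Harder--Narasimhan factors of $F'$ for $h_t\Omega$, of ranks $r_k$, and put $x_k=c_1(F_k)/r_k-c_1(F')/r$. Bogomolov's inequality for products of ample classes \cite[Cor.~4.7]{Miy} says that $\Delta(F_k)\cdot\Omega\ge0$. Hence
\[-\sum_kr_k\,x_k^2\,\Omega\le\Delta\cdot\Omega/r\le\kappa.\]
We also have $|x_kh_t\Omega|\le m(t)$. Decompose $x_k$ and $H_s-A$ into a multiple of $h_t$ and an orthogonal part, for the form defined by $\Omega$. This form is negative semidefinite on the orthogonal parts. The Cauchy--Schwarz inequality then gives
\[|x_k\,(H_s-A)\,\Omega|\le\kappa(1+m(t)).\]
The maximum defining $m(t)$ is attained at a step of the filtration. Using that step as a competitor at $t'$, we obtain
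\[m(t)\le m(t')+\kappa|t-t'|(1+m(t)).\]
So $1+m(t)$ at most doubles over an interval of length $1/(2\kappa)$. We go from $t=0$ to $t=1$ for $i=n-2,\dots,0$ in turn, and conclude that $m(H_s^{n-1})\le\kappa$.

Now let $s\to0$, for each fixed subsheaf. The sheaves $F$ and $F'$ agree outside a subset of codimension two in $\hX$. So the maximal $H$-slope of $F$ is bounded by a constant depending only on $K$ and $c$. Torsion-free sheaves with fixed Hilbert polynomial and bounded maximal slope form a bounded set \cite[Thm.~3.3.7]{HL}.\qed

\subsection{The chamber structure}
Let $K\subset\Mov$ be a rational polytope. Consider the limit sheaves that are semistable for some class in $K$, and their saturated subsheaves $G$. By Theorem~\ref{thm:bounded} and Lemma~\ref{lem:xi}, only finitely many of the linear forms $\xi(G)$ fail to be positive on all of $K$. Their signs divide $K$ into finitely many convex \emph{cells}, of various dimensions. Each point is a convex combination of rational points of its own cell.

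\begin{thm}[Variation]\label{thm:walls}
The Main Theorem holds for every $\alpha\in K$. The space $\overline M_\alpha$ and the map $u$ depend only on the cell of $\alpha$, and $L_\alpha$ depends linearly on $\alpha$ within a cell.

If $\alpha$ lies in the closure of the cell of $\alpha'$, then $M_\alpha$ is open in $M_{\alpha'}$. Its identity map extends to a birational morphism from its closure in $\overline M_{\alpha'}$ onto $\overline M_\alpha$.
\end{thm}
\begin{proof}
For limit sheaves, semistability and Jordan--H\"older filtrations are constant on cells. A fibre of a family as in the Main Theorem agrees with a limit sheaf outside a subset of codimension two in $X$. To see this, restrict the family to a curve and take the reflexive pull-back to $\hX$. So the families in the Main Theorem, and their ideal bundles, depend only on the cell.

By uniqueness, $(\overline M_\alpha,u)$ is the same for all rational points of a cell. Property (3) determines $L_\alpha$ and shows that it is linear there. For real $\alpha$ we take the same space and the corresponding convex combination of ample classes. Properties (1)--(3) follow.

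For the second part we may assume that $\alpha$ and $\alpha'$ are rational. An $\alpha$-stable bundle is $\alpha'$-stable. An $\alpha'$-semistable limit sheaf is $\alpha$-semistable, and its $\alpha'$-stable factors all have the same $\alpha$-slope.

Take a component of $M_{\alpha'}$ that meets $M_\alpha$, and a complete family $Y$ for it as in Proposition~\ref{prop:Y}. After shrinking $Y^\circ$, this is also a complete family for $\alpha$. By additivity, the value of $u$ for $\alpha'$ determines its value for $\alpha$. So the contraction of Theorem~\ref{thm:semiample} for $\alpha$ factors through the contraction for $\alpha'$. Dividing by $\Gamma$ gives the required morphism.
\end{proof}

Every class in $\Mov$ lies in such a polytope. This completes the proof of the Main Theorem.

\end{document}
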